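# The manifold hypothesis under Gaussian noise: learning and denoising in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Data drawn from a distribution $P$ on $\mathbb R^n$ are observed after the addition of Gaussian noise $N(0,\sigma^2I)$. We show that the noisy distribution can be learned, and the data denoised, in time polynomial in $n$ and in the covering number of the support of $P$. The exponent is an absolute constant.

1. If $P$ is supported on $k$ balls of radius $\sigma$, the noisy distribution can be learned to total variation error $\epsilon$ in time $(nk/\epsilon)^{O(1)}$. This covers manifolds of bounded volume and reach, for which we also obtain a nearly Bayes-optimal denoiser. It covers arbitrary mixtures of $k$ Gaussians of covariance $\sigma^2I$ as well. Earlier algorithms for both problems took quasi-polynomial time.
2. For arbitrary $P$ on the unit ball, testing the manifold hypothesis from noisy data reduces in polynomial time to testing it from clean data. The admissible noise level does not depend on $n$.
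3. For fixed $d$, a $d$-manifold of volume $V$ and reach $\tau$ can be fitted in time polynomial in $n$ and $V/\tau^d$ for $\sigma$ up to order $\tau/\sqrt{\ln(V/\tau^d)}$. This order is optimal.

All three results rest on an algorithm that locates every small ball of non-negligible mass, with no assumption on the rest of $P$.

## 1. Introduction

High dimensional measurements usually carry an error in every coordinate. Suppose that the clean signal lies on a manifold and that each of its $n$ coordinates receives an independent error of size $\sigma$. The data then lie at distance about $\sigma\sqrt n$ from the manifold, which may far exceed its diameter. Fefferman, Mitter and Narayanan [1] showed that the manifold hypothesis can be tested from a number of samples independent of $n$. Their test measures mean-squared distance, however, and the noise contributes about $\sigma^2n$ to this quantity.

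Our goal is to undo the noise at a cost polynomial in $n$ and in the number $k$ of small balls needed to cover the manifold.

One line of work on this problem is geometric. Fefferman, Ivanov, Lassas and Narayanan [2] fit a manifold when $\sigma$ is below roughly $\tau/\sqrt{n'}$, where $n'$ is the smaller of $n$ and a power of $V/\tau^d$. In [3] they allow any $\sigma$, under a convexity assumption on the manifold and with a sample size exponential in $(\sigma\ln(V/\tau^d))^2$. Further methods appear in [4, 5, 6]. Rates of convergence for fixed geometric parameters are studied in [7]. We are concerned instead with how the cost grows with those parameters.

A second line of work, going back to Dasgupta [8], treats manifolds of dimension zero, that is, mixtures of $k$ Gaussians. Regev and Vijayaraghavan [9] showed that separation of order $\sigma\sqrt{\ln k}$ is the threshold for estimating the means from polynomially many samples. Quasi-polynomial algorithms at this separation were given in [10, 11, 12]. Liu and Li [13] obtained polynomial time at separation $\sigma(\ln k)^{1/2+c}$.

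Without separation one can still try to learn the density. Diakonikolas and Kane [14] did so in time $\mathrm{poly}(n)(k/\epsilon)^{O(\ln^2k)}$. They later obtained polynomial time when all the means lie in one ball of radius $O(\sigma\sqrt{\ln k})$, together with results on parameter estimation at the threshold separation [15]. Diffusion models lead to quasi-polynomial algorithms [16, 17], and that of Gatmiry, Kelner and Lee [16] applies to manifolds. To our knowledge the following question has remained open, even in dimension zero.

*Can a distribution of covering number $k$, observed through Gaussian noise, be learned in time polynomial in $n$ and $k$?*

Theorem 2 shows that it can.

We take from [13] the idea of representing high order moments implicitly, by projecting one tensor factor at a time. Its use for approximating Hermite expansions within one ball is due to [15]. We add three things:

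- a weighting of the samples that makes the projections succeed whatever $P$ does outside the ball of interest;
- a way to extract from the projections a direction in which to move the center of that ball;
- a way to assemble the local expansions that tolerates the mass they miss.

### 1.1. Definitions

**Definition 1 (noisy samples).** Let $X$ have law $P$ on $\mathbb R^n$, let $Z$ be an independent standard Gaussian vector, and let $\sigma>0$ be known. A *sample* is an independent copy of $Y=X+\sigma Z$. We write $p$ for the density of $Y$ and $\gamma$ for that of $Z$. A closed ball $B(z,r)$ is *$\alpha$-heavy* if $P(B(z,r))\ge\alpha$.

**Definition 2 (manifolds).** The *reach* of a closed set is the supremum of the $t$ such that every point within distance $t$ of the set has a unique nearest point in it. Let $\mathcal G(d,V,\tau)$ consist of the compact $d$-dimensional $C^2$ submanifolds of the unit ball, without boundary and not necessarily connected, of volume at most $V$ and reach at least $\tau$. For a set $S$, put $\mathcal L(S,P)=\int\operatorname{dist}(x,S)^2\,dP(x)$.

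Let $M\in\mathcal G(d,V,\tau)$, let $x,y\in M$, and let $v$ belong to the tangent space $T_xM$. Then
$$\operatorname{dist}(y-x,T_xM)\le\frac{|y-x|^2}{2\tau},\qquad \operatorname{dist}(x+v,M)\le\frac{|v|^2}{2\tau}.\tag{1}$$
The first bound is [18, Theorem 4.18]. The second holds because unit speed geodesics have acceleration at most $1/\tau$.

Let $\omega_d$ be the volume of the unit $d$-ball. For $r\le\tau$, the set $M\cap B(x,r)$ has volume at least $\omega_d(r/2)^d$ [19, Lemma 5.3]. Hence, for every $r>0$, the manifold is covered by
$$N(r):=\left\lceil\frac{4^dV}{\omega_d\min(r,\tau)^d}\right\rceil$$
balls of radius $r$. Its uniform measure gives mass at least $1/N(r)$ to each ball $B(x,r)$ with $x\in M$.

**Definition 3 (test).** A *test with tolerance $\epsilon$* must make one of the following assertions, and it succeeds if the assertion is true. Here $C_d$ depends only on $d$.

- (i) Some $M\in\mathcal G(d,C_dV,\tau/C_d)$ has $\mathcal L(M,P)\le C_d\epsilon$.
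- (ii) No $M\in\mathcal G(d,V,\tau)$ has $\mathcal L(M,P)\le\epsilon$.

After a change of parameters, the main result of [1] is such a test for noiseless samples from any $P$ on the unit ball, with any prescribed probability of success less than one.

### 1.2. A note on constants

The letter $C$ denotes an absolute constant whose value may change between occurrences. In particular, it does not depend on $d$. The *cost* of an algorithm counts samples and arithmetic operations on real numbers. We allow elementary functions, Gaussian random numbers, and diagonalization of a symmetric matrix at polynomial cost. Each stage of an algorithm uses fresh samples.

## 2. Learning, testing and fitting in the presence of noise

The basic result makes no assumption on $P$.

**Theorem 1.** *Let $0<\alpha\le1/100$ and $r\ge\sigma\sqrt{\ln(1/\alpha)}$. An algorithm of cost $(n/\alpha)^C$ outputs at most $4/\alpha$ points with the following property. With probability at least $1-\alpha$, the center of every $\alpha$-heavy ball of radius $r$ is within $Cr$ of one of them.*

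Its main consequence holds at every noise level.

**Theorem 2.** *Let $0<\eta\le1/100$. Suppose that some union of $k$ balls of radius $\sigma\sqrt{\ln(k/\eta)}$ has $P$-mass at least $1-\eta$. An algorithm of cost $(nk/\eta)^C$ outputs a function $\hat p\ge0$ such that, with probability at least $9/10$,*
$$\|\hat p-p\|_{L^1}\le C\eta^{1/4}.$$
*Evaluating $\hat p$, or sampling from its normalization, has expected cost $(nk/\eta)^C$.*

**Corollary 3.** *Let $0<\epsilon\le1/2$. Each of the following can be done with probability at least $9/10$.*

*(a) Any mixture $\sum_{i=1}^kw_iN(\mu_i,\sigma^2I)$ can be learned to total variation error $\epsilon$ at cost $(nk/\epsilon)^C$. Nothing is assumed about the weights or the means.*

*(b) If $P$ is supported on some $M\in\mathcal G(d,V,\tau)$, the law of $Y$ can be learned to total variation error $\epsilon$ at cost $(nN(\sigma)/\epsilon)^C$. If also $\sigma\le1$, then at cost $(nN(\sigma)/(\sigma\epsilon))^C$ one can construct and evaluate a map $\hat x$ with*
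$$\mathbb E|\hat x(Y)-X|^2\le\inf_f\mathbb E|f(Y)-X|^2+\epsilon,$$
*the infimum being over all measurable maps.*

A test cannot assume that $P$ has small covering number. It needs a denoiser that certifies its own error.

**Theorem 4.** *Let $P$ be any distribution on the unit ball. Let $k\ge1$, $0<\epsilon\le1/100$ and $\sigma^2\le\epsilon/\ln(k/\epsilon)$. At cost $(nk/\epsilon)^C$ one can compute a number $\Delta$, and construct and evaluate a randomized map $Y\mapsto\hat X$ into the unit ball, such that with probability at least $9/10$,*
$$\mathbb E|\hat X-X|^2\le\Delta\le C\Big(\epsilon+\inf_{|S|\le k}\mathcal L(S,P)\Big).$$

**Corollary 5.** *Under these hypotheses with $k=N(\sqrt\epsilon)$, there is a test with tolerance $\epsilon$ that uses only noisy samples and succeeds with probability at least $4/5$. Its cost is $(nk/\epsilon)^C$ times that of one noiseless test with tolerance $C\epsilon$.*

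Thus the condition $\sigma^2n\lesssim\epsilon$, under which the noise could simply be ignored, is replaced by $\sigma^2\ln(k/\epsilon)\le\epsilon$.

**Theorem 6.** *Let $P$ be supported on $M\in\mathcal G(d,V,\tau)$, and suppose that $B(x,r)$ is $\alpha$-heavy for every $x\in M$. Assume that $\alpha\le1/100$ and $\sigma\sqrt{\ln(1/\alpha)}\le r\le\tau/C$. At cost $(n\tau/(\alpha r))^C$ one can compute a finite union of convex hulls that, with probability at least $9/10$, is within Hausdorff distance $Cr^2/\tau$ of $M$.*

For uniform $P$, fixed $d$ and $r$ a small multiple of $\tau$, this permits $\sigma$ of order $\tau/\sqrt{\ln(V/\tau^d)}$. No polynomial sample bound extends to noise of a larger order.

**Theorem 7.** *Fix $d$, $C_d$ and $E>0$. There is a constant $A_E$ with the following property. For arbitrarily large values of $V/\tau^d$, there are $n$ and $\sigma\le A_E\tau/\sqrt{\ln(V/\tau^d)}$ such that $(V/\tau^d)^E$ samples do not suffice to perform either of these tasks with success probability $2/3$:*

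*(a) to estimate every $M\in\mathcal G(d,V,\tau)$ to Hausdorff error less than $\tau$, when $P$ is uniform on $M$;*

*(b) to test with tolerance $\tau^2/(3C_d)$.*

## 3. Overview of the algorithm

We maintain a short list of points such that every heavy ball is within distance $R$ of the list, and we repeatedly halve $R$.

Place the origin at a listed point and let $m$ be of order $\ln(1/\alpha)$. In Section 5 we find a subspace of $(\mathbb R^n)^{\otimes m}$, of dimension only $C^m$, that captures the moments of the part of $P$ near the origin. Distant points could inflate this dimension, and their distances cannot be measured accurately in high dimension. We therefore suppress only those points whose tensor powers look large in the subspace found so far.

In Section 6 we contract this subspace, one factor at a time, against independent views of a single sample. If the sample comes from a heavy ball, the contraction grows quickly on average. A step of quick growth exposes a direction correlated with the center of the ball. Moving along all such directions reduces $R$ but lengthens the list, which is pruned in Section 7.

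When $R$ is of order $\sigma\sqrt{\ln(1/\alpha)}$, the same subspaces give a short linear representation of the density near each listed point (Section 8). These representations are combined in Section 9.

## 4. Tools

### 4.1. Independent views of one sample

The following splitting of a Gaussian observation is standard. Draw independent standard Gaussian vectors $G_1,\dots,G_j$, let $\bar G$ be their average, and put $\tilde G_i=\sqrt j\,(G_i-\bar G)$. Then
$$\operatorname{Cov}(\tilde G_i,\tilde G_{i'})=(j\delta_{ii'}-1)I.$$
Given $X$, the vectors $Y+\sigma\tilde G_i$ are therefore independent with law $N(X,j\sigma^2I)$. We call them *views* of $X$. Their variance can be raised by adding further noise.

### 4.2. Tensor trains

We store subspaces as tensor trains [20]. A *train* of length $m$ and width $K$ is a sequence of linear isometries $U_j:\mathbb R^{K_j}\to(\mathbb R^n)^{\otimes j}$, $0\le j\le m$, with $K_j\le K$ and
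$$U_0=1,\qquad U_j=(U_{j-1}\otimes I)Q_j.$$
Here $Q_j$ is a $K_{j-1}n\times K_j$ matrix with orthonormal columns. Only the $Q_j$ are stored. For vectors $w_i$ and $n\times n$ matrices $B_i$, recursion on $j$ computes
$$U_j^{\top}(w_1\otimes\dots\otimes w_j)\quad\text{and}\quad U_j^\top(B_1\otimes\dots\otimes B_j)U_j\tag{2}$$
at cost polynomial in $j,n,K$.

### 4.3. Nearest points of a list

For a finite set $\Lambda$, let $\|y\|_\Lambda$ be the maximum of $\langle y,u\rangle$ over the unit vectors $u$ joining two points of $\Lambda$. It is zero if $|\Lambda|=1$. This seminorm is at most $|y|$, with equality on differences of points of $\Lambda$. A union bound, followed by integration, gives
$$\mathbb P(\|Z\|_\Lambda>t)\le|\Lambda|^2e^{-t^2/2},\qquad \mathbb E\big[\|Z\|_\Lambda^2\mid\mathcal E\big]\le2+2\ln\frac{|\Lambda|^2}{\mathbb P(\mathcal E)}\tag{3}$$
for every event $\mathcal E$ of positive probability.

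Let $\hat c$ and $c$ be points of $\Lambda$ nearest to $Y$ and $X$ respectively. Then $|\hat c-c|^2\le2\langle Y-c,\hat c-c\rangle$, so $|\hat c-c|\le2\|Y-c\|_\Lambda$. Consequently
$$|\hat c-X|\le3\operatorname{dist}(X,\Lambda)+2\sigma\|Z\|_\Lambda.\tag{4}$$

### 4.4. Hermite tensors

The symmetric tensors $H_j(y)$ are defined by
$$\frac{\gamma(y-x)}{\gamma(y)}=\sum_{j\ge0}\frac{\langle x^{\otimes j},H_j(y)\rangle}{j!}.\tag{5}$$
Functions $\langle T,H_j\rangle$ of different degrees $j$ are orthogonal in $L^2(\gamma)$, and $\|\langle T,H_j\rangle\|^2_{L^2(\gamma)}\le j!\,|T|^2$ for every tensor $T$.

The tensor $H_j(y)$ is a sum over partial matchings of its $j$ indices, with a factor $-I$ for each pair and a factor $y$ for each unmatched index. By Wick's formula, therefore,
$$H_j(y)=\mathbb E\big[(y+\tilde G_1)\otimes\dots\otimes(y+\tilde G_j)\big].\tag{6}$$

## 5. A key lemma

**Lemma 8.** *Let $\xi$ be a random vector in $\mathbb R^n$ with arbitrary law. Suppose that we can draw independent copies of $(\xi+Z_1,\dots,\xi+Z_{4m})$, where the $Z_i$ are independent standard Gaussian vectors, independent of $\xi$. Let $b\ge1$, $K\in\mathbb N$ and $0<\beta\le1/2$.*

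*At cost $(mnK/\beta)^C$ one can compute a train of length $m$ and width $K$ with the following property. With probability at least $1-\beta$, the projection $\Pi=U_mU_m^\top$ satisfies*
$$\mathbb E\Big[\mathbf 1_{|\xi|\le b}\,\langle v,(I-\Pi)\xi^{\otimes m}\rangle^2\Big]\le\frac{100\,(12b^2)^m}{\sqrt K}\tag{7}$$
*for every unit tensor $v$.*

It will matter that $b$ enters (7) only through the natural factor $b^{2m}$. The proof uses a bound on negative moments.

**Claim 1.** *Let $\Psi$ be a positive function of $\ell$ vector variables. Suppose that in each variable $w$, with the others fixed, it has the form $w^\top Aw+\operatorname{tr}A$ with $A\succeq0$. Then, for every $x$,*
$$\mathbb E\,\frac1{\Psi(x+Z_1,\dots,x+Z_\ell)}\le\frac{4^\ell}{\Psi(x,\dots,x)}.$$

*Proof.* If $\ell=1$, then $\Psi(x)\le2\Psi(x+Z)+2Z^\top AZ$ and $\Psi(x+Z)\ge\operatorname{tr}A>0$. Hence
$$\frac{\Psi(x)}{\Psi(x+Z)}\le2+\frac{2Z^\top AZ}{\operatorname{tr}A},$$
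and the right side has mean $4$. For general $\ell$, integrate one variable at a time. ∎

*Proof of Lemma 8.* Given $U_{j-1}$, start from $U=U_{j-1}\otimes I$. As long as the number $J$ of columns of $U$ exceeds $K$, apply the halving step below, which replaces $U$ by an isometry onto a subspace of its range of dimension $\lceil J/2\rceil$. The final $U$ is $U_j$.

**Weights.** For $\mathbf w=(w_1,\dots,w_j)$, define
$$F(\mathbf w)=U^\top(w_1\otimes\dots\otimes w_j),\qquad S(\mathbf w)=U^\top\Big(\bigotimes_{i\le j}(w_iw_i^\top+I)\Big)U,$$
$$\Psi(\mathbf w,\mathbf w')=\operatorname{tr}\big(S(\mathbf w)S(\mathbf w')\big)+J^{-1}\operatorname{tr}S(\mathbf w)\operatorname{tr}S(\mathbf w').$$
These can be computed by (2). The function $\Psi$ is positive because $S\succeq I$. In each of its $2j$ variables $w$, it is a positive linear functional of $ww^\top+I$. So Claim 1 applies to it.

Take four disjoint groups $\mathbf W^1,\dots,\mathbf W^4$ of $j$ views of one $\xi$. Put $f_\xi=F(\xi,\dots,\xi)$ and $S_\xi=S(\xi,\dots,\xi)$. Given $\xi$, each $F(\mathbf W^i)$ has mean $f_\xi$ and second moment matrix $S_\xi$. In particular, $S_\xi\succeq f_\xi f_\xi^\top$. Set
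$$T=4J(3b^2)^{2j},\qquad\Theta=4^j\sqrt T=2(12b^2)^j\sqrt J,\qquad \pi(\xi)=\mathbb P\big(\Psi(\mathbf W^1,\mathbf W^2)\le T\mid\xi\big).$$

If $|\xi|\le b$, then
$$\mathbb E[S(\mathbf W^1)\mid\xi]=U^\top(\xi\xi^\top+2I)^{\otimes j}U\preceq(3b^2)^jI.$$
Thus $\mathbb E[\Psi(\mathbf W^1,\mathbf W^2)\mid\xi]\le T/2$, and
$$\pi(\xi)\ge\tfrac12\qquad\text{whenever }|\xi|\le b.\tag{8}$$
For every $\xi$, Claim 1 and Markov's inequality give $\pi(\xi)\Psi(\xi,\dots,\xi)\le16^jT$. Therefore
$$\pi(\xi)\Big(|f_\xi|^4+J^{-1}(\operatorname{tr}S_\xi)^2\Big)\le\Theta^2\qquad\text{for all }\xi\in\mathbb R^n.\tag{9}$$

**Halving.** The observable matrix
$$\mathbf 1\{\Psi(\mathbf W^1,\mathbf W^2)\le T\}\;F(\mathbf W^3)F(\mathbf W^4)^\top$$
has mean $\Sigma=\mathbb E[\pi(\xi)f_\xi f_\xi^\top]$. By (9), its squared Frobenius norm has mean at most $J\Theta^2$, and
$$\operatorname{tr}\Sigma\le\big(\mathbb E\,\pi(\xi)|f_\xi|^4\big)^{1/2}\le\Theta .$$
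Let $\hat\Sigma$ be the symmetrized average of $\lceil J^3/\beta'\rceil$ independent copies. By Chebyshev's inequality, $\|\hat\Sigma-\Sigma\|\le\Theta/J$ with probability at least $1-\beta'$. There are at most $mn$ halving steps in all, so we take $\beta'=\beta/(mn)$.

Keep the top $\lceil J/2\rceil$ eigenvectors of $\hat\Sigma$. Let $\mathcal D\subset(\mathbb R^n)^{\otimes j}$ be the image under $U$ of the span of the others. The eigenvalues of $\Sigma$ after the first $\lceil J/2\rceil$ are at most $2\Theta/J$. Hence the quadratic form of $\Sigma$ is at most $4\Theta/J$ on the discarded unit vectors. By (8),
$$\mathbb E\big[\mathbf 1_{|\xi|\le b}\langle v,\xi^{\otimes j}\rangle^2\big]\le16(12b^2)^jJ^{-1/2}|v|^2\qquad(v\in\mathcal D).\tag{10}$$

**Summing the errors.** Let $v\in\mathcal D\otimes(\mathbb R^n)^{\otimes(m-j)}$. Write $v=\sum_iv_i\otimes e_i$ with $v_i\in\mathcal D$ and the $e_i$ orthonormal. By Cauchy–Schwarz,
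$$\langle v,\xi^{\otimes m}\rangle^2\le|\xi|^{2(m-j)}\sum_i\langle v_i,\xi^{\otimes j}\rangle^2.$$
So (10) gives $\mathbb E[\mathbf 1_{|\xi|\le b}\langle v,\xi^{\otimes m}\rangle^2]\le\lambda_{\mathcal D}|v|^2$, where $\lambda_{\mathcal D}=16\cdot12^jb^{2m}J^{-1/2}$.

As $\mathcal D$ runs through all halving steps, the spaces $\mathcal D\otimes(\mathbb R^n)^{\otimes(m-j)}$ form an orthogonal decomposition of $\ker\Pi$. By the triangle inequality and Cauchy–Schwarz, the left side of (7) is at most $\sum_{\mathcal D}\lambda_{\mathcal D}$. For each $j$, the successive values of $J$ exceed $K$, and each is at most $2/3$ of the previous one. Thus
$$\sum_{\mathcal D}\lambda_{\mathcal D}\le16\cdot\frac{12}{11}\cdot\frac{1}{1-\sqrt{2/3}}\cdot\frac{(12b^2)^m}{\sqrt K}\le\frac{100(12b^2)^m}{\sqrt K}.\qquad∎$$

## 6. Moving a center toward a heavy ball

The conditioning argument in this section is akin to information-theoretic proofs of de Finetti theorems [21].

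**Lemma 9.** *There is an absolute constant $\theta<1$ with the following property. Let $m\ge\ln(1/\alpha)$ be a positive integer and let $R\ge C(r+\sigma\sqrt m)$. Given $c\in\mathbb R^n$, one can compute at cost $(ne^m)^C$ a list of at most $e^{Cm}$ points. For each $\alpha$-heavy ball $B(z,r)$ with $|z-c|\le R$, this list contains a point within $\theta R$ of $z$ with probability at least $1/2$.*

*Proof.* Fix an integer $C_1\ge(800\cdot48e)^2$, and put
$$K=C_1^m,\qquad b=2\sqrt{24C_1},\qquad\theta^2=1-\frac1{2b^2},\qquad s=\frac R{b-1}.$$
By the hypothesis on $R$, we may assume that $s\ge\max(4r,2\sigma\sqrt m)$. Let $\xi=(X-c)/s$ and $\zeta=(z-c)/s$. Each sample provides $4m$ views of $\xi$ with unit noise. Moreover,
$$|\zeta|\le b-1,\qquad\mathbb P(|\xi-\zeta|\le1/4)\ge e^{-m}.$$
We put $c$ itself on the list. This settles the case $|\zeta|\le b/2+1$, so assume that $|\zeta|>b/2+1$.

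Apply Lemma 8 with $\beta=1/4$, and suppose that (7) holds. Take $v=(\zeta/|\zeta|)^{\otimes m}$. If $|\xi-\zeta|\le1/4$, then $|\xi|\le b$ and $\langle v,\xi^{\otimes m}\rangle\ge(b/2)^m$. On the other hand, (7) gives
$$\mathbb P\Big(|\xi|\le b,\ |\langle v,(I-\Pi)\xi^{\otimes m}\rangle|>\tfrac12(b/2)^m\Big)\le\frac{400\cdot48^m}{\sqrt K}\le\frac{e^{-m}}2.$$
Hence, with probability at least $e^{-m}/2$, a fresh $\xi$ satisfies
$$|\xi-\zeta|\le\tfrac14,\qquad|\Pi\xi^{\otimes m}|^2\ge\tfrac14(b/2)^{2m}\ge2\cdot3^mK.\tag{11}$$

Condition on such a $\xi$, and let $W_1,\dots,W_m$ be views of it. Define
$$\Phi_j=\operatorname{tr}\Big(\Pi\,\big(W_1W_1^\top\otimes\dots\otimes W_jW_j^\top\otimes I^{\otimes(m-j)}\big)\Big).$$
Then $\Phi_0\le K$ and $\Phi_m=|\Pi(W_1\otimes\dots\otimes W_m)|^2$. By Jensen's inequality and (11), $\mathbb E\Phi_m\ge2\cdot3^mK$.

We can write $\Phi_j=W_j^\top A_jW_j$, where $A_j\succeq0$ depends only on $W_1,\dots,W_{j-1}$ and has trace $\Phi_{j-1}$. The matrix $A_j$ can be computed by (2). We have
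$$\mathbb E[\Phi_j\mid W_1,\dots,W_{j-1}]=\xi^\top A_j\xi+\Phi_{j-1}.\tag{12}$$
Let $\mathcal E$ be the event that $\xi^\top A_j\xi>2\operatorname{tr}A_j$ for some $j$. Whether this happens at step $j$ is decided before $W_j$ is drawn. Induction using (12) therefore gives $\mathbb E[\Phi_m\mathbf 1_{\mathcal E^c}]\le3^mK$. Hence
$$\mathbb E[\Phi_m\mathbf 1_{\mathcal E}]\ge3^mK.$$

Every real Gaussian variable $g$, centered or not, has $\mathbb Eg^4\le3(\mathbb Eg^2)^2$. Diagonalizing $A_j$ and using Minkowski's inequality and (12), we obtain
$$\mathbb E[\Phi_j^2\mid W_1,\dots,W_{j-1}]\le3(b^2+1)^2\Phi_{j-1}^2.$$
Thus $\mathbb E\Phi_m^2\le3^m(b^2+1)^{2m}K^2$. By Cauchy–Schwarz, $\mathbb P(\mathcal E)\ge(b^2+1)^{-2m}$.

For each $j$ with $A_j\ne0$, choose an orthonormal eigenbasis of $A_j$. Add $c\pm su$ to the list for each basis vector $u$ whose eigenvalue is at least $b^{-2}\operatorname{tr}A_j$. There are at most $b^2$ such vectors. The other eigenvectors contribute at most $\operatorname{tr}A_j$ to $\xi^\top A_j\xi$. So on $\mathcal E$ one of the selected vectors, with a suitable sign, has $\langle u,\xi\rangle>1$. Then $\langle u,\zeta\rangle>3/4$, and
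$$|\zeta-u|^2\le(b-1)^2-\tfrac12\le\theta^2(b-1)^2.$$
This says that $|z-(c+su)|\le\theta R$.

One fresh sample thus succeeds with probability at least $\frac12e^{-m}(b^2+1)^{-2m}$. We run the procedure on $e^{Cm}$ samples, so that one of them succeeds with probability at least $3/4$. ∎

## 7. Pruning the list

Fix a maximal family of disjoint $\alpha$-heavy balls of radius $r$, and call their centers *targets*. There are at most $1/\alpha$ targets. The center of any $\alpha$-heavy ball of radius $r$ is within $2r$ of a target, so it is enough to locate the targets. The next lemma follows the list reduction of [10].

**Lemma 10.** *Suppose that every target is within $R$ of a list $\Lambda$, where $R\ge2r$ and $R^2\ge8\sigma^2\ln(2|\Lambda|^2)$. At cost $(n|\Lambda|/(\alpha\beta))^C$ one can select at most $4/\alpha$ points of $\Lambda$ such that, with probability at least $1-\beta$, every target is within $5R$ of one of them.*

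*Proof.* Associate with $c\in\Lambda$ the cell $\{y:\|y-c\|_\Lambda\le2R\}$. Draw $\lceil8/(\alpha^2\beta)\rceil$ samples, and retain the points whose cells contain at least a fraction $\alpha/4$ of them. From the retained points, select a maximal subset with pairwise distances greater than $4R$. Its cells are disjoint, so it has at most $4/\alpha$ elements.

If $c$ is within $R$ of a target, then by (3) its cell has probability at least $\alpha/2$. By Chebyshev's inequality, $c$ is retained with probability at least $1-\alpha\beta$. In that case it is within $4R$ of a selected point. Take a union bound over the targets. ∎

*Proof of Theorem 1.* Begin with a list of $\lceil\alpha^{-2}\rceil$ samples. A sample is within $r+\sigma\sqrt{2n}$ of a given target with probability at least $\alpha/2$. So, except with probability $\alpha^{-1}e^{-1/(2\alpha)}\le\alpha/2$, every target is within $R=C_*nr$ of the list. Here $C_*$ is a large absolute constant.

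As long as $R\ge C_*r$, perform the following round, with $m=\lceil\ln(R/(\alpha r))\rceil$. Fix an absolute integer $t$ with $\theta^t\le1/10$.

1. Apply Lemma 9 independently $4m$ times to each listed point, and take the union of the outputs as the new list. Do this $t$ times, with radii $R,\theta R,\dots,\theta^{t-1}R$.
2. Apply Lemma 10 with radius $R/10$ and $\beta=e^{-m}$. Replace $R$ by $R/2$.

Throughout the round the list has at most $e^{Cm}$ points. The hypotheses of both lemmas therefore reduce to $R\ge C(r+\sigma\sqrt m)$. This holds for large $C_*$, because $\sigma\sqrt m\le r\sqrt{2+\ln(R/r)}$.

The round fails with probability at most
$$t\alpha^{-1}16^{-m}+e^{-m}\le2e^{-m}\le2\alpha r/R.$$
The sum over all rounds is at most $4\alpha/C_*\le\alpha/2$. There are at most $1+\log_2n$ rounds, and in each of them $e^m\le Cn/\alpha$. The total cost is $(n/\alpha)^C$. ∎

## 8. Finding good local features

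In this section and the next we rescale so that $\sigma=1$.

**Lemma 11.** *Let $c\in\mathbb R^n$, $R\ge1$ and $0<\delta,\beta\le1/2$. Put $B=(ne^{R^2}/(\delta\beta))^C$. At cost $B$ one can construct a map $\phi$ on $\mathbb R^n$ with at most $B$ components, which can be evaluated at cost $B$. With probability at least $1-\beta$, it satisfies $\|\phi\|_{L^2(\gamma)}\le B$ and has the following property. For every Borel set $S\subset B(c,R)$ there is a vector $a$ with $|a|\le e^{R^2/2}$ and*
$$\left\|\int_S\frac{\gamma(\,\cdot-(x-c))}{\gamma}\,dP(x)-a\cdot\phi\right\|_{L^2(\gamma)}\le\delta.$$

*Proof.* Let $T_j=\int_S(x-c)^{\otimes j}dP(x)$. By (5), the function to be approximated is $\sum_j\langle T_j,H_j\rangle/j!$. Its terms of degree greater than $m$ have total squared norm at most
$$\sum_{j>m}\frac{R^{2j}}{j!}\le2^{-m}e^{2R^2}.$$
This is at most $\delta^2/9$ for $m=\lceil C(R^2+\ln(1/\delta))\rceil$.

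For each $1\le j\le m$, apply Lemma 8 with length $j$ and failure probability $\beta/(2m)$, taking $\xi=(X-c)/(2\sqrt j)$ and $b=\max(1,R/(2\sqrt j))$. Let $U^{(j)}$ be the resulting isometry and $\Pi_j$ the projection onto its range. Since $48jb^2\le48m$, inequality (7) and Cauchy–Schwarz give
$$\sum_{j=1}^m\frac{|(I-\Pi_j)T_j|^2}{j!}\le\frac{100}{\sqrt K}\sum_{j=1}^m\frac{(48m)^j}{j!}\le\frac{100e^{48m}}{\sqrt K},$$
simultaneously for all $S$. Choose $K$ so that this is at most $\delta^2/9$.

Put
$$a_j=\frac{U^{(j)\top}T_j}{\sqrt{j!}},\qquad\psi_j=\frac{U^{(j)\top}H_j}{\sqrt{j!}},$$
with $a_0=P(S)$ and $\psi_0=1$. Then $|a|^2\le e^{R^2}$, and $a\cdot\psi$ approximates the given function to within $2\delta/3$.

It remains to replace $\psi$ by a map that is easy to evaluate. By (6), $\psi_j(y)$ is the mean of
$$U^{(j)\top}\big((y+\tilde G_1)\otimes\dots\otimes(y+\tilde G_j)\big)\big/\sqrt{j!}.\tag{13}$$
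Draw $\ell$ independent copies of $(\tilde G_1,\dots,\tilde G_j)$ once and for all. Let $\phi_j(y)$ be the average of (13) over these copies, and let $\phi_0=1$.

When $y$ has density $\gamma$, the factors in (13) are independent with law $N(0,jI)$. The mean square of (13) is then at most $Kj^j/j!\le Ke^m$. Hence
$$\mathbb E\|\phi-\psi\|_{L^2(\gamma)}^2\le mKe^m/\ell.$$
For $\ell$ of the permitted size, Markov's inequality gives $\|\phi-\psi\|_{L^2(\gamma)}\le\delta e^{-R^2/2}/3$ with probability at least $1-\beta/2$. Since $\|\psi\|^2_{L^2(\gamma)}\le1+mK$, both conclusions follow. ∎

## 9. Patching local features together

The features describe only the part of $P$ that lies near the list. The remaining mass is small, but the features may be very large on it, so a linear estimator could be badly biased. The following lemma avoids this difficulty. Its error bound does not depend on the number of features or on the size of the coefficients. The proof is in the Appendix.

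**Lemma 12.** *Let $p,q$ be positive probability densities that can be sampled. Suppose that $q$ and functions $u_1,\dots,u_J$ with values in $[-1,1]$ can be evaluated. Let $B\ge1$ and $0<\eta\le1/2$. Suppose that there are a function $p_0$ and coefficients $a_i$ such that*
$$0\le p_0\le p,\qquad\int(p-p_0)\le\eta,\qquad\sum_i|a_i|\le B,\qquad\Big\|\frac{p_0}q-\sum_ia_iu_i\Big\|_{L^2(q)}\le\eta.$$
*Using $(JB/\eta)^C$ samples, evaluations and operations, one can construct and evaluate a function $\hat p$ with $0\le\hat p\le2B^2q/\eta$. With probability at least $99/100$, it satisfies $\|\hat p-p\|_{L^1}\le C\eta^{1/4}$.*

*Proof of Theorem 2.* Call a quantity *polynomial* if it is at most $(nk/\eta)^C$. Apply Theorem 1 with $\alpha=\eta/k$ and $r=\sqrt{\ln(1/\alpha)}$. It returns $c_1,\dots,c_l$ with $l\le4/\alpha$.

Those of the $k$ given balls that are not $\alpha$-heavy have total mass at most $\eta$. Hence, for $R=Cr$, there are disjoint Borel sets $S_i\subset B(c_i,R)$ of total mass at least $1-2\eta$. Note that $e^{R^2}$ is polynomial. Put
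$$\gamma_i=\gamma(\cdot-c_i),\qquad q=\frac1l\sum_i\gamma_i,\qquad p_0=\sum_i\int_{S_i}\gamma(\cdot-x)\,dP(x).$$

Apply Lemma 11 at each $c_i$, with $\delta=\eta l^{-3/2}$ and $\beta=1/(100l)$, obtaining maps $\phi^i$. Let $u$ be the concatenation of the maps $\phi^i(\cdot-c_i)\gamma_i/q$. Since $\gamma_i\le lq$, every function $h$ satisfies
$$\|h\gamma_i/q\|_{L^2(q)}\le\sqrt l\,\|h\|_{L^2(\gamma_i)}.$$
It follows that $\|p_0/q-a\cdot u\|_{L^2(q)}\le\eta$ for some $a$, and that $|a|$, $\|u\|_{L^2(q)}$ and $\|p_0/q\|_{L^2(q)}$ are polynomial.

For a polynomial threshold $T$, Cauchy–Schwarz and Markov's inequality give
$$\int_{|u|>T}p_0\le\|p_0/q\|_{L^2(q)}\,\|u\|_{L^2(q)}\,T^{-1}\le\eta.$$
Replace $p_0$ by $p_0\mathbf 1_{|u|\le T}$, replace $u$ by $u\mathbf 1_{|u|\le T}/T$, and replace $a$ by $Ta$. Lemma 12 now applies, with $3\eta$ in place of $\eta$ and with polynomial $J$ and $B$. Finally, $\hat p/q$ is polynomially bounded, so the normalization of $\hat p$ can be sampled by rejection from $q$. ∎

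*Proof of Corollary 3.* The statements on total variation follow from Theorem 2 with $\eta=(\epsilon/C)^4$, taking $k=N(\sigma)$ in part (b).

We turn to the denoiser. In our units, $P$ is supported in the ball of radius $\varrho=1/\sigma\ge1$. Differentiating under the integral gives
$$\mathbb E[X\mid Y=y]=y+\nabla\ln p(y),\qquad\nabla^2\ln p(y)=\operatorname{Cov}(X\mid Y=y)-I.$$
In particular, $|\partial_i^2\ln p|\le\varrho^2$.

For a small $h>0$, learn $\hat p$ with $\|\hat p-p\|_{L^1}\le h^4$. The set where $|\hat p/p-1|\le h^2$ contains $Y$ with probability at least $1-h^2$. For each coordinate vector $e_i$, the laws of $Y$ and $Y+he_i$ differ by at most $h$ in total variation. So, with probability at least $1-4nh$, this set contains $Y$ and all the points $Y+he_i$. In that case
$$\left|\frac{\ln\hat p(Y+he_i)-\ln\hat p(Y)}h-\partial_i\ln p(Y)\right|\le C\varrho^2h .$$

Define $\hat x(y)$ by adding these difference quotients to $y$ and projecting onto the ball of radius $\varrho$. Set $\hat x(y)=0$ if a logarithm is undefined. Then
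$$\mathbb E\big|\hat x(Y)-\mathbb E[X\mid Y]\big|^2\le Cn\varrho^4h.$$
The left side equals the excess of the mean-squared error of $\hat x$ over the optimum. Take $h=\epsilon/(Cn\varrho^4)$. Returning to the original units multiplies this excess by $\sigma^2\le1$. ∎

## 10. The mean-squared error of a denoised point

*Proof of Theorem 4.* Let $\alpha=\epsilon/k$. Apply Theorem 1 with the radii $\sqrt\epsilon,2\sqrt\epsilon,4\sqrt\epsilon,\dots$, ending with the first that is at least $2$. The probability that any run fails is at most $\epsilon\log_2(8/\sqrt\epsilon)<0.07$. Let $\Lambda$ be the union of the lists, projected onto the unit ball. Then $|\Lambda|\le\alpha^{-3}$.

Let $S$ be a set of at most $k$ points, which we may take in the unit ball. For $z\in S$, let $r_z$ be the smallest of our radii for which $B(z,r_z)$ is $\alpha$-heavy. Then $\operatorname{dist}(z,\Lambda)\le Cr_z$.

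The balls $B(z,r_z/2)$ with $r_z>\sqrt\epsilon$ have total mass at most $k\alpha=\epsilon$. Let $x$ lie outside them, and let $z$ be its nearest point in $S$. Then $r_z\le\sqrt\epsilon+2|x-z|$, so $\operatorname{dist}(x,\Lambda)\le C(\sqrt\epsilon+\operatorname{dist}(x,S))$. On the exceptional balls, $\operatorname{dist}(x,\Lambda)\le2$. Therefore
$$\mathcal L(\Lambda,P)\le C(\epsilon+\mathcal L(S,P)).$$

Take three views $Y_1,Y_2,Y_3$ of $X$, and let $\hat X$ be the point of $\Lambda$ nearest to $Y_1$. By (3) and (4),
$$\mathbb E|\hat X-X|^2\le C\mathcal L(\Lambda,P)+C\sigma^2\ln(1/\alpha)\le C(\epsilon+\mathcal L(S,P)).$$
The observable quantity $\langle Y_2-\hat X,Y_3-\hat X\rangle$ has mean $\mathbb E|\hat X-X|^2$ and variance at most $Cn$. Estimate its mean to within $\epsilon$, and let $\Delta$ be the estimate plus $\epsilon$. ∎

*Proof of Corollary 5.* Suppose that some $M\in\mathcal G(d,V,\tau)$ has $\mathcal L(M,P)\le\epsilon$. The centers of a $\sqrt\epsilon$-cover of $M$ form a set $S$ with $|S|\le k$ and $\mathcal L(S,P)\le4\epsilon$. Hence $\Delta\le C_2\epsilon$ for an absolute constant $C_2$. So if $\Delta>C_2\epsilon$, we assert (ii).

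Otherwise, let $\hat P$ be the law of $\hat X$. For every set $M$,
$$\Big|\sqrt{\mathcal L(M,P)}-\sqrt{\mathcal L(M,\hat P)}\Big|\le\sqrt{C_2\epsilon}.$$
Run the noiseless test on $\hat P$ with tolerance $(1+\sqrt{C_2})^2\epsilon$. Assertion (ii) for $\hat P$ implies (ii) for $P$ with tolerance $\epsilon$. Assertion (i) for $\hat P$ implies (i) for $P$ with a larger $C_d$. ∎

## 11. Fitting the manifold

We average within the cells of the list and then take local convex hulls, as in [22].

*Proof of Theorem 6.* Theorem 1 gives a list $\Lambda$ of at most $4/\alpha$ points such that every point of $M$ is within $Cr$ of $\Lambda$. Take two views $Y_1,Y_2$, and let $\hat c$ be the point of $\Lambda$ nearest to $Y_1$. Put $\pi_c=\mathbb P(\hat c=c)$. Using empirical frequencies, retain every $c$ with $\pi_c\ge\alpha^2/8$ and no $c$ with $\pi_c<\alpha^2/16$.

For a retained $c$, (3) and (4) give $\mathbb E[|X-c|^2\mid\hat c=c]\le Cr^2$. Let
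$$\mu_c=\mathbb E[X\mid\hat c=c]=\mathbb E[Y_2\mid\hat c=c].$$
Then $|\mu_c-c|\le Cr$. If $x$ is a point of $M$ nearest to $c$, then $|X-x|\le2|X-c|$. By (1), the normal component of $\mu_c-x$ at $x$ is at most $Cr^2/\tau$, and its tangential component is at most $Cr$. By (1) again, $\operatorname{dist}(\mu_c,M)\le Cr^2/\tau$. The conditional variance of $Y_2$ is at most $Cnr^2$, so all the $\mu_c$ can be estimated to within $r^2/\tau$ at the stated cost. Let $\Gamma$ be the set of estimates.

Let $x\in M$. By (3) and (4), $|\hat c-x|\le Cr$ with probability at least $\alpha/2$. So some $c$ within $Cr$ of $x$ has $\pi_c\ge\alpha^2/8$. We conclude that there is $\rho=Cr\le\tau/10$ such that every point of $\Gamma$ is within $\rho^2/\tau$ of $M$, and every point of $M$ is within $\rho$ of $\Gamma$. Output
$$\hat M=\bigcup_{z\in\Gamma}\operatorname{conv}\big(\Gamma\cap B(z,6\rho)\big).$$

Let $z\in\Gamma$, and let $x\in M$ be nearest to it. Relative to $x$, the points of $\Gamma\cap B(z,6\rho)$ have normal components at most $C\rho^2/\tau$ and tangential components at most $7\rho$. The same is true of their convex combinations. By (1), these are within $C\rho^2/\tau$ of $M$.

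Conversely, let $x\in M$. For each unit vector $v\in T_xM$, the point $x+3\rho v$ is within $2\rho$ of some $z\in\Gamma$, by (1). This $z$ lies in $B(x,5\rho)$ and satisfies $\langle z-x,v\rangle>0$. By the separation theorem, some convex combination of $\Gamma\cap B(x,5\rho)$ has zero tangential component relative to $x$. That combination belongs to $\hat M$ and is within $C\rho^2/\tau$ of $x$. ∎

## 12. The noise threshold

The counting argument for part (a) is that of Regev and Vijayaraghavan [9].

*Proof of Theorem 7.* Fix an integer $A\ge110$ with $A/20>E\ln A+1$, and let $n\to\infty$. We take $\sigma=1$ and $\tau=\sqrt n/(4A)$. Dividing all lengths by $2\sqrt n$ afterwards places the construction in the unit ball.

By comparing volumes, $B(0,\sqrt n)$ contains a set $S$ of $A^n$ points with pairwise distances at least $4\tau$. Let $k=\lceil(3A/4)^n\rceil$, and let $V$ be $k$ times the volume of a $d$-sphere of radius $\tau$. The translates of a fixed such sphere by at most $k$ points of $S$ form a manifold of reach at least $\tau$ and volume at most $V$. For large $n$ we have $V/\tau^d\le A^n$, so the bound on $\sigma$ holds with $A_E=4A\sqrt{\ln A}$.

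For a distribution $P$ on $S$, expand $p/\gamma$ by (5). Its norm in $L^2(\gamma)$ is at most $e^{n/2}$. Let $t=\lfloor An/8\rfloor$ and $\delta=e^{-An/20}$. The terms of degree greater than $t$ have total squared norm at most
$$\sum_{j>t}\frac{n^j}{j!}\le e^{-t-1}e^{en}\le\delta^2.$$
The remaining part lies in the space of polynomials of degree at most $t$, whose dimension is
$$\binom{t+n}n\le\big(e(1+A/8)\big)^n\le(A/2)^n.$$
Since $(V/\tau^d)^E\delta\to0$, densities at $L^1$ distance at most $4\delta$ cannot be distinguished with the given number of samples.

(a) The ball of radius $e^{n/2}$ in this polynomial space is covered by $(3e^{n/2}/\delta)^{(A/2)^n}$ balls of radius $\delta$. For large $n$ this number is less than $2^k-1$. Consider the uniform measures on the nonempty subsets of a fixed $k$-point subset of $S$. Two of them must have noisy densities within $4\delta$ in $L^1$. Convolving both with the uniform measure on the sphere does not increase this distance. It produces the uniform measures on two manifolds at Hausdorff distance at least $2\tau$.

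(b) Let $P_1$ be uniform on $S$. By Carathéodory's theorem, some $P_0$ supported on at most $(A/2)^n$ points of $S$ has the same moments through degree $t$. The two noisy densities are within $2\delta$ in $L^1$. By translating a sphere that passes through the origin, we see that $P_0$ is supported on a member of $\mathcal G(d,V,\tau)$. So (ii) is false for $P_0$.

Any $M\in\mathcal G(d,C_dV,\tau/C_d)$ is covered by $O(k)$ balls of radius $\tau/2$. Each of them comes within $\tau$ of at most one point of $S$. Since $k=o(A^n)$, we get $\mathcal L(M,P_1)\ge\tau^2/2$ for large $n$. So (i) is false for $P_1$. ∎

## 13. Conclusion

A distribution of small covering number, observed through isotropic Gaussian noise of known variance, can be learned and denoised in polynomial time. Below the noise threshold, the underlying manifold can be fitted in polynomial time, and the manifold hypothesis can be tested with polynomial overhead.

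Several limitations remain. Our exponents are absolute but very large. The estimate $\hat p$ is not itself a Gaussian mixture. Corollary 5 does not speed up the noiseless test that it calls. Theorem 7 shows that the noise threshold is sharp for errors comparable to the reach, and we make no such claim for smaller errors.

## Appendix. Proof of Lemma 12

We use the boosting scheme of [23], with test functions that depend on the current estimate, as in [24].

Replace $p$ and $p_0$ by $(p+q)/2$ and $(p_0+q)/2$, and adjoin the constant feature $1$. The hypotheses still hold, and now $q/p\le2$. If $\tilde p$ approximates the new density, then $(2\tilde p-q)_+$ approximates the original one with at most twice the error.

**The iteration.** Put $\omega=\eta/B^2$ and $\nu=\eta\omega/6$. We maintain a function $\rho$ with values in $[0,2]$, initially $1$, which is meant to imitate $q/p$. For a bounded function $t$, let
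$$D(t)=\int(\rho p-q)\,t.$$
In each round, use fresh samples from $p$ and $q$ to estimate $D(t)$ to within $\nu$ for each of the functions
$$t=u_i,\qquad t=\tfrac12\rho\,u_iu_j,\qquad t=\frac{\omega}{\rho+\omega}.$$
All of them are bounded by $1$. If some estimate exceeds $2\nu$ in absolute value, choose the sign of $t$ so that $D(t)\ge\nu$. Then replace $\rho$ by $\rho-\nu t$, truncated to $[0,2]$. Otherwise, stop.

The quantity $\int(\rho-q/p)^2p$ is at most $4$. An update lowers it by at least $2\nu D(t)-\nu^2\ge\nu^2$, because truncation cannot increase it. Hence there are at most $4/\nu^2$ updates, and polynomially many samples make all the estimates accurate with probability at least $99/100$. The value $\rho(y)$ is computed from $u(y)$ by replaying the updates.

**The error.** At termination, $|D(t)|\le3\nu$ for every test function. Let $g=\sum_ia_iu_i$, so that $|g|\le B$ and $1-2\eta\le\int gq\le1+\eta$. Put
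$$A=\int\rho g^2q,\qquad\tilde p=\frac q{\rho+\omega}.$$
By linearity, $D(g)$, $D(\rho g^2)$ and $D(1/(\rho+\omega))$ are each at most $\eta$ in absolute value. Thus
$$\int\rho gp\le1+2\eta,\qquad\int\rho^2g^2p\le A+\eta,\qquad\int\tilde p\le1+\eta.$$

Write $gq=p-(p-p_0)-(p_0-gq)$, multiply by $\rho g$, and integrate. Applying Cauchy–Schwarz to the last two terms gives
$$A\le1+2\eta+\sqrt{\eta(A+\eta)}+\eta\sqrt{2A}.$$
It follows that $A\le1+C\sqrt\eta$. Therefore
$$\int\frac{(gq-\tilde p)^2}{\tilde p}=A+\omega\int g^2q-2\int gq+\int\tilde p\le C\sqrt\eta .$$
By Cauchy–Schwarz, $\|gq-\tilde p\|_{L^1}\le C\eta^{1/4}$. Since $\|gq-p\|_{L^1}\le2\eta$ and $\tilde p\le q/\omega$, the lemma follows. ∎
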